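\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}
\numberwithin{equation}{section}

\newcommand{\mC}{{\mathbb C}}
\newcommand{\Cp}{{\mathbb C}_p}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{An isogeny theorem for arboreal Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we ask whether a rational map over a number field is determined by the Galois action on the tree of iterated preimages of a point. We prove a dynamical analogue of the isogeny theorem of Faltings: a Galois-equivariant isomorphism of two such trees is given, along almost every path, by a periodic algebraic correspondence. This holds if one of the maps has negative Lyapunov exponent at a finite place, in particular if it is post-critically finite, unless both maps are powering, Chebyshev or Latt\`es maps. We show that the representation associated to $x^2+c$, $c\ne0,-2$, determines both $c$ and the base point, over any number field. We also compute the growth rate of the different in towers of iterated preimages over $p$-adic fields.
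\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

In this paper, we show that the Cantor action of an absolute Galois group which comes from iterating a rational map remembers the map. Our main result is a dynamical analogue of the theorem of Faltings \cite{Fal} that an abelian variety over a number field is determined up to isogeny by its Tate module. We start with the background needed to state it.

\medskip
Let $K$ be a number field with absolute Galois group $G_K$, and let $f\in K(x)$ be a rational map of degree $d\geq2$. A point is \emph{post-critical} if it equals $f^n(c)$ for a critical point $c$ and some $n\geq1$, and $f$ is \emph{post-critically finite} if there are finitely many such points. We call $f$ \emph{special} if it is conjugate to $x^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map.

If $\alpha\in\mP^1(K)$ is not post-critical, then the sets $V_n=f^{-n}(\alpha)$ are the levels of a rooted $d$-ary tree $T(f,\alpha)$, in which $a\in V_{n+1}$ is joined to $f(a)\in V_n$. The action of $G_K$ on this tree is the \emph{arboreal representation} of $(f,\alpha)$, see \cite{Jones}. A \emph{path} is a sequence $(a_n)_{n\geq0}$ with $a_0=\alpha$ and $f(a_{n+1})=a_n$. The paths form a Cantor set, which we equip with the uniform probability measure.

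Lukina \cite{Luk} began the classification of such Cantor actions. For quadratic polynomials and a transcendental base point, she proved that the asymptotic discriminant is stable for $x^2$ and $x^2-2$, and wild in all other cases. This invariant depends only on the image of the representation. Here we consider the representations themselves, at base points in $K$.

\begin{defn}
An \emph{\bf isomorphism} of arboreal representations is an isomorphism of rooted trees $\phi:T(f,\alpha)\to T(g,\beta)$ which commutes with $G_K$.
\end{defn}

Equivalently, $\phi$ is a conjugacy of the two Cantor actions which is an isometry for the standard metrics. The role of isogenies is played by the following curves.

\begin{defn}
A \emph{\bf periodic correspondence} between $f$ and $g$ is an irreducible curve $\cC\subset\mP^1\times\mP^1$ over $\overline K$ which is periodic under $f\times g$ and projects onto both factors. Given an isomorphism $\phi$, a path $(a_n)$ is \emph{\bf algebraic} if some periodic correspondence contains $(a_n,\phi(a_n))$ for infinitely many $n$.
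\end{defn}

All the points $(a_n,\phi(a_n))$ of an algebraic path lie on one finite cycle of curves. The normalization of a periodic correspondence has a self-map which is semiconjugate to iterates of both $f$ and $g$. Such curves are classified in \cite{MS,Pak}.

For a place $v$ of $K$, the \emph{Lyapunov exponent} is $L_v(f)=\int\log f^\#\,d\mu_{f,v}$. Here $\mu_{f,v}$ is the equilibrium measure of $f$ at $v$, and $f^\#$ is the norm of the derivative in the chordal metric. At a finite place this number may be negative.

\medskip
Our main theorem is the following.

\begin{thm}\label{thm-main}
Let $f$ and $g$ be rational maps of degree $d\geq2$ over a number field $K$, not both special, and suppose $L_v(f)<0$ for some finite place $v$. Let $\alpha,\beta\in\mP^1(K)$ not be post-critical for $f$ and $g$ respectively, and let $\phi:T(f,\alpha)\to T(g,\beta)$ be an isomorphism of arboreal representations. Then almost every path is algebraic. In particular, $(\alpha,\beta)$ lies on a periodic correspondence between $f$ and $g$.
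\end{thm}

We assume nothing about the size of the Galois groups or about the irreducibility of the iterates. The condition $L_v(f)<0$ holds if $f$ has good and inseparable reduction at $v$. For example, it holds for $x^d+c$ if $v$ divides $d$ and $c$ is integral at $v$. By the product formula, it also holds at some place for every post-critically finite map.

\begin{cor}\label{cor-pcf}
The conclusion of Theorem \ref{thm-main} holds whenever $f$ is post-critically finite and $f$ and $g$ are not both special.
\end{cor}

For quadratic polynomials we remove the condition on the Lyapunov exponent, and we obtain a complete classification.

\begin{thm}\label{thm-quad}
Let $f=x^2+c$ and $g=x^2+c'$ be defined over a number field $K$, with $c,c'\notin\{0,-2\}$. Let $\alpha,\beta\in K$ not be post-critical for $f$ and $g$ respectively. If $\phi:T(f,\alpha)\to T(g,\beta)$ is an isomorphism of arboreal representations, then $c=c'$, $\alpha=\beta$, and $\phi$ is the identity.
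\end{thm}

The proof of Theorem \ref{thm-main} rests on a local result, which recovers a negative Lyapunov exponent from the Galois action. We write $\fd$ for the different, and normalize $|p|=1/p$.

\begin{thm}\label{thm-diff}
Let $k$ be a finite extension of $\mQ_p$, let $f\in k(x)$ have degree $d\geq2$ and Lyapunov exponent $L(f)$, and let $\alpha\in\mP^1(k)$ not be post-critical. Then
$$\lim_{n\to\infty}\frac1{n\,d^n}\sum_{a\in f^{-n}(\alpha)}\log|\fd_{k(a)/k}|^{-1}=\max\{0,-L(f)\}.$$
\end{thm}

Aitken, Hajir and Maire \cite{AHM} showed that post-critically finite polynomials give finitely ramified towers of number fields. They asked whether such towers can be tamely ramified, or have bounded root discriminant. This never happens.

\begin{cor}\label{cor-rd}
Let $f\in K(x)$ be post-critically finite of degree $d\geq2$, and let $\alpha\in\mP^1(K)$ not be post-critical. Then the root discriminant of $K(f^{-n}(\alpha))$ is at least $d^{\,n/2-o(n)}$, and the wild ramification in this tower is unbounded at some prime.
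\end{cor}

\medskip
We now discuss earlier work. Over function fields, Bridy, Doyle, Ghioca, Hsia and Tucker \cite{BDGHT} proved that the towers of distinct non-isotrivial unicritical polynomials of prime power degree are disjoint over a finite extension. Over number fields the image of an arboreal representation is unknown in general. Benedetto, Ghioca, Juul and Tucker \cite{BGJT} determined it outside a thin set of base points for post-critically finite maps whose monodromy group is a $p$-group. The pairs $(f,\alpha)$ with abelian image were recently classified by Ferraguti and Pagano \cite{FP} and by Ji, Song and Xie \cite{JSX}. For $(g,\beta)=(f,\alpha)$, Theorem \ref{thm-main} concerns the related problem of finding the centralizer of an arbitrary image. Ramification in towers of preimages was computed for particular classes of polynomials in \cite{AHM,Sing}. We do not know of an earlier isogeny theorem for non-special maps over number fields.

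Several ideas in the proofs come from elsewhere. The period of a path in Section \ref{sec-periods} is modelled on Fontaine's period map for Tate modules \cite{Fon82}, and Section \ref{sec-monodromy} uses linearization in the manner of Lubin \cite{Lub}. Playing ramification against small heights goes back to Amoroso and Dvornicich \cite{AD}. Equidistribution is combined with Levin's theorem in \cite{GNY}. Our use of the Subspace Theorem follows \cite{CZ,MR}.

Our methods leave the following questions open.

\begin{prob}
{\rm Does Theorem \ref{thm-main} hold when $L_v(f)\geq0$ at all finite places? Is there a version which assumes only that the two representations have the same kernel?}
\end{prob}

Here is the plan of the paper. Section \ref{sec-discs} contains background on $p$-adic dynamics. In Section \ref{sec-periods} we prove the lower bound in Theorem \ref{thm-diff}. In Section \ref{sec-interp} we prove the upper bound, and deduce from the equality of the two bounds that $\phi$ is asymptotically $p$-adic analytic. In Section \ref{sec-monodromy} we show that only special maps have $p$-adic analytic monodromy. Theorem \ref{thm-main} is proved in Section \ref{sec-proof}: if $\phi$ is not algebraic, then equidistribution allows us to twist $\phi$ by any monodromy element, and so the monodromy is analytic. Theorem \ref{thm-quad} is proved in Section \ref{sec-quad}.

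\section{Generic discs and Lyapunov exponents}\label{sec-discs}

In Sections \ref{sec-discs}--\ref{sec-monodromy}, $k$ is a finite extension of $\mQ_p$, $\cO$ is the ring of integers of $\Cp$, and $f\in k(x)$ has degree $d\geq2$. We set $w=w(f)=\max\{0,-L(f)\}$.

\subsection{The equilibrium measure}
We use the following facts from \cite{BR,FRL}. The equilibrium measure $\mu$ is an invariant ergodic probability measure on the Berkovich line over $\Cp$. Its support is the Julia set, it has no atoms in $\mP^1(\Cp)$, and $\log f^\#$ is integrable. The exceptional set of $f$ consists of at most two superattracting points. If a probability measure $\rho$ does not charge this set, then $d^{-n}(f^n)^*\rho\to\mu$.

Let $\alpha\in\mP^1(k)$ be neither periodic nor post-critical. By the holomorphic fixed point formula, $f$ has a non-repelling fixed point, and small open discs about it are mapped into themselves. So after a finite extension of $k$ and a conjugation we may assume that
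\begin{equation}\label{eq-normal}
\alpha\in\cO,\qquad f^{-1}(\cO)\subset\cO .
\end{equation}
If $f$ and $\alpha$ are defined over a number field, this can be done over a number field. We assume \eqref{eq-normal} from now on. Then all vertices of $T(f,\alpha)$ lie in $\cO$, the measure $\mu$ lives on the closed unit disc, and $L(f)=\int\log|f'|\,d\mu$.

Write $f^j=P_j/Q_j$ with coprime $P_j,Q_j\in k[x]$. Using the resultant, we see that $|Q_j|$ is bounded below on $f^{-j}(\cO)$. In particular, for every $\e>0$ there is $\rho>0$ such that
\begin{equation}\label{eq-lip}
|f(y)-f(x)|\leq\max\{|f'(x)|,\e\}\,|y-x|\quad\textrm{for }x\in f^{-1}(\cO),\ |y-x|\leq\rho .
\end{equation}

\subsection{Generic discs}
Let $\Omega$ denote a complete algebraically closed extension of $\Cp$ with value group $\mathbb R_{>0}$. A point $a\in\Omega$ defines the Berkovich point $h\mapsto|h(a)|$, and every point of the Berkovich affine line arises in this way for a suitable $\Omega$. Set
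$$r(a)=\inf_{z\in\Cp}|a-z|,\qquad D_a=\{x\in\Omega\mid|x-a|<r(a)\}.$$
The radius $r(a)$ depends only on the Berkovich point, and it is positive if and only if $a\notin\Cp$. In that case we call $D_a$ the \emph{generic disc} of $a$. A \emph{normalized coordinate} on $D_a$ is an affine coordinate $z$ in which $a=0$ and $D_a=\{|z|<1\}$.

\begin{lemma}\label{lemma-disc}
Let $a\in\Omega\setminus\Cp$, and let $h\in\Cp(x)$ be non-constant. Then $h(D_a)=D_{h(a)}$. In normalized coordinates $h$ is a power series $H=\sum_{n\geq1}H_nz^n$, which is a unit of $\cO_\Omega[[z]]$ times a monic polynomial with simple zeros, all in the open unit disc. The number $\delta=|H_1|$ satisfies
\begin{equation}\label{eq-delta}
\delta=\frac{|h'(a)|\,r(a)}{r(h(a))}=\prod_{h(x)=h(a),\ x\ne a}\min\Big\{1,\frac{|x-a|}{r(a)}\Big\}.
\end{equation}
Moreover, $|(\deg h)!|\leq\delta\leq1$, and
\begin{equation}\label{eq-H}
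|H(z)|\leq\delta\max_{n\geq1}n|z|^n,\qquad|H(z)-H(z')|=\delta|z-z'|\ \textrm{ if }|z|,|z'|\leq|p|^2 .
\end{equation}
\end{lemma}

\proof The disc $D_a$ has no point of $\Cp$, and so no pole or critical point of $h$. Thus $h(D_a)$ is an open disc about $h(a)$, of radius $R$ say. It has no point of $\Cp$, so $R\leq r(h(a))$. Choose $c_n\in\Cp$ such that $|c_n-a|$ decreases strictly to $r(a)$. Then $|c_n-y|\to\max\{|a-y|,r(a)\}$ for all $y\in\Omega$. Factoring $h-h(a)$ into linear factors, we get $|h(c_n)-h(a)|\to R$. Hence $R\geq r(h(a))$.

The same factorization gives the form of $H$ and \eqref{eq-delta}. Since $H'$ has no zeros, $|nH_n|\leq\delta$ for all $n$. Also $|H_n|=1$ for some $n\leq\deg h$. The remaining claims follow.
\endproof

We write $\delta_j(a)$ for the number \eqref{eq-delta} with $h=f^j$, and we set $\delta_j(a)=1$ if $r(a)=0$. This is a Borel function on the Berkovich line, and $\delta_{i+j}(a)=\delta_i(a)\delta_j(f^i(a))$.

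\begin{lemma}\label{lemma-lyap}
We have $\int\log\delta_j\,d\mu=-jw$. If $w>0$, then $r>0$ almost everywhere.
\end{lemma}

\proof It suffices to take $j=1$. By ergodicity, either $r>0$ or $r=0$ almost everywhere. In the first case $\log\delta_1-\log|f'|=\log r-\log r\circ f$ is an integrable coboundary, so its integral is zero. Thus $\int\log\delta_1\,d\mu=L(f)$, and $L(f)\leq0$.

In the second case we must show that $L(f)\geq0$. Otherwise, for small $\e$, the ergodic theorem gives a point $x\in\cO$ of the Julia set with $\prod_{i<n}\max\{|f'(f^i(x))|,\e\}\to0$. By \eqref{eq-lip}, the diameters of the images of a small disc about $x$ tend to zero. Then $x$ is in the Fatou set, which is a contradiction.
\endproof

\begin{lemma}\label{lemma-ld}
Suppose $w>0$, and let $\eta>0$. There are $C,c>0$ such that, for every vertex $t$ of $T(f,\alpha)$ and every $n$, the proportion of $s\in f^{-n}(t)$ with $|(f^n)'(s)|>e^{-(w-\eta)n}$ is at most $Ce^{-cn}$.
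\end{lemma}

\proof Choose $M$ so that $\varphi=\max\{\log|f'|,-M\}$ has integral less than $-w+\eta/3$. This function is bounded and continuous on the preimage of the closed unit disc.

Let $t_i$ be vertices, and let $m_i\to\infty$. Any weak limit $\rho$ of the measures $m_i^{-1}\sum_{l=1}^{m_i}d^{-l}(f^l)^*[t_i]$, where $[t_i]$ is the Dirac mass, satisfies $f^*\rho=d\rho$. A small forward invariant neighborhood of the exceptional set misses $\alpha$, and so misses the whole tree. Hence $\rho=\mu$.

It follows that there is $m$ such that, for every vertex $t$, the sum of $\varphi$ over the first $m$ steps of a random path from $t$ has expectation at most $(-w+2\eta/3)m$. Cut the path into blocks of length $m$ and apply the Azuma--Hoeffding inequality.
\endproof

\section{Periods of paths}\label{sec-periods}

For a vertex $a$, set $\Delta(a)=\log|\fd_{k(a)/k}|^{-1}$. In this section we prove the following.

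\begin{prop}\label{prop-lower}
For almost every path we have $\liminf_n\Delta(a_n)/n\geq w$.
\end{prop}

We may assume that $w>0$.

\subsection{The ring of periods}
Let $A=A_{\rm inf}/(\ker\theta)^2$ and $B=A[1/p]=B_{\rm dR}^+/{\rm Fil}^2$. We recall their standard properties from \cite{Fon94}. The ring $A$ has no $p$-torsion, and $\theta:B\to\Cp$ maps $A$ onto $\cO$. The kernel $I\subset B$ of $\theta$ has square zero and is a line over $\Cp$, with $I\cap A=\xi A=\cO\xi$ for a generator $\xi$. We give $I$ the norm $|y\xi|=|y|$.

The group $\Gal(\overline k/k)$ acts on $A$, and it acts on $I$ by isometries. The field $\overline k$ embeds equivariantly in $B$, compatibly with $\theta$, and the integers of unramified extensions of $\mQ_p$ land in $A$. There is a non-zero $\bt\in I$ on which the Galois group acts by the cyclotomic character $\chi_{\rm cyc}$, and there are primitive $p^m$-th roots of unity $\zeta_m$ with
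\begin{equation}\label{eq-zeta}
\zeta_m+\zeta_m\bt/p^m\in A .
\end{equation}

For $x\in\cO$, we denote by $\tilde x$ any element of $A$ with $\theta(\tilde x)=x$. Two such lifts differ by an element of $I$ of norm at most $1$. If $h\in\overline k(x)$ has no pole at $\theta(X)$, then $h(X+y)=h(X)+h'(\theta(X))y$ for $y\in I$. Multiplying by a power of $p$, we assume that $P_j$ and $Q_j$ have coefficients in $k\cap A$.

\begin{lemma}\label{lemma-B}
The following is true.
\begin{enumerate}
\item If $x$ is an integer of a finite extension $L$ of $\mQ_p$, then $|x-\tilde x|\leq|\fd_{L/\mQ_p}|^{-1}$.
\item There are constants $C_j\geq1$ such that $|f^j(\tilde s)-\tilde t|\leq C_j$ if $t=f^j(s)\in\cO$.
\item There is a constant $c_p$, depending only on $p$, with the following property. Let $k'/k$ be finite and let $m$ be large in terms of $k'$. If $y\in I$ satisfies $|\sigma y-y|\leq\e$ for all $\sigma\in\Gal(\overline k/k'(\zeta_m))$, then $|y|\leq c_p\,p^m\e$.
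\end{enumerate}
\end{lemma}

\proof For $(1)$, let $\pi$ be a uniformizer of $L$, with minimal polynomial $E$ over the integers $W$ of the maximal unramified subfield. From $0=E(\tilde\pi)+E'(\pi)(\pi-\tilde\pi)$ we get $|\pi-\tilde\pi|\leq|E'(\pi)|^{-1}$. Now write $x=h(\pi)$ with $h\in W[X]$.

For $(2)$, we have $f^j(\tilde s)-\tilde t=(P_j(\tilde s)-\tilde tQ_j(\tilde s))/Q_j(s)$. The numerator is in $I\cap A$, and $|Q_j(s)|$ is bounded below.

Statement $(3)$ is a form of Tate's theorem \cite{Tate}. In its proof all implied constants depend only on $p$. Write $y=u\bt$. Let $k'_\infty$ be the completion of $\bigcup_mk'(\zeta_m)$. By the Ax--Sen--Tate theorem \cite{Ax}, $u$ is within $O(\e)$ of some $u'\in k'_\infty$. For large $m$, a topological generator $\gamma$ of the Galois group of the cyclotomic tower over $k'(\zeta_m)$ has $|\chi_{\rm cyc}(\gamma)-1|=p^{-m}$. Also for large $m$, the normalized trace gives a $\gamma$-invariant splitting $k'_\infty=k'(\zeta_m)\oplus X_m$, such that the projections and the inverse of $\gamma-1$ on $X_m$ have norm $O(1)$, see \cite[Proposition 4.1.1]{BC}. The inverse of $\chi_{\rm cyc}(\gamma)\gamma-1$ therefore has norm $p^m$ on the first summand and $O(1)$ on the second. Since $(\chi_{\rm cyc}(\gamma)\gamma-1)u'=O(\e)$, the claim follows.
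\endproof

\subsection{The period of a path}
Let $(a_n)$ be a path. By Lemma \ref{lemma-B}(2),
\begin{equation}\label{eq-cauchy}
|f^{n+1}(\tilde a_{n+1})-f^n(\tilde a_n)|\leq C_1|(f^n)'(a_n)| .
\end{equation}
By Lemma \ref{lemma-ld} and the Borel--Cantelli lemma, almost every path satisfies $\limsup_n\frac1n\log|(f^n)'(a_n)|\leq-w$. For such a path we define the \emph{period}
$$\Pi=\lim_n\big(\alpha-f^n(\tilde a_n)\big)=\lim_n\,(f^n)'(a_n)(a_n-\tilde a_n)\in I .$$
If $\Pi\ne0$, then for large $n$ Lemma \ref{lemma-B}(1) gives
$$|\fd_{k(a_n)/\mQ_p}|^{-1}\geq|a_n-\tilde a_n|=|\Pi|\,/\,|(f^n)'(a_n)| .$$
So Proposition \ref{prop-lower} will follow if we show that $\Pi\ne0$ almost surely.

Let $j\geq1$, and let $\e<1$ be in $|\Cp^\times|$. Denote by $E(j,\e)$ the set of $t\in\cO$ for which there is a subset $S\subset f^{-j}(t)$ of more than $d^j/2$ points, with
\begin{equation}\label{eq-E}
|(f^j)'(s)|\leq\e\quad\textrm{and}\quad|f^j(\tilde s)-f^j(\tilde s')|\leq\e\qquad\textrm{for all }s,s'\in S .
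\end{equation}
By the first condition, the second one does not depend on the choice of the lifts.

\begin{lemma}\label{lemma-E}
There is a constant $c$, depending only on $p$, such that $E(j,\e)$ is covered by finitely many closed discs of radius $c\e$.
\end{lemma}

\proof We first show that $E=E(j,\e)$ is first-order definable, with parameters, in the valued field $\Cp$. Let $M\geq1$. We have $A_{\rm inf}=W(\cO^\flat)$, and we may take $\xi=[p^\flat]-p$. Then $[p^\flat]^{M+1}\in(p^M,\xi^2)$. For every $l$, the map $x\mapsto(x^{1/p^l})^\sharp$ identifies $\cO^\flat/(p^\flat)^{p^l}$ with $\cO/p$. So for large $l$, the ring $A/p^MA$ is the quotient of $W_M(\cO/p)$ by a principal ideal, and $\theta$ modulo $p^M$ is given by $(x_i)\mapsto\sum p^ix_i^{p^{l-i}}$. Thus this ring and the map $\theta$ are interpretable in $\Cp$.

The second condition in \eqref{eq-E} says that $P_j(\tilde s)Q_j(\tilde s')-P_j(\tilde s')Q_j(\tilde s)=\xi y$ for some $y\in A$ with $|\theta(y)|\leq\e|Q_j(s)Q_j(s')|$. This upper bound is at least $|p|^M$ for some fixed $M$, and then the condition can be tested in $A/p^MA$. So $E$ is definable.

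By quantifier elimination for algebraically closed valued fields, $E$ is a finite union of sets, each of which is a point or a disc minus finitely many proper subdiscs and points \cite{Hol}. Such a set with outer radius $R$ contains open discs of all radii less than $R$. So it suffices to show that if $E$ contains a disc $\{|x-z|<|\rho|\}$, where $z,\rho\in\overline k\cap\cO$, then $|\rho|\leq c\e$.

Let $k'=k(z,\rho)$ and $t_m=z+\rho(\zeta_m-1)\in E$. Let $S$ be as in \eqref{eq-E} for $t_m$, choose $s\in S$, and put $y_m=t_m-f^j(\tilde s)\in I$. If $\sigma\in\Gal(\overline k/k'(\zeta_m))$, then $\sigma(S)$ also satisfies \eqref{eq-E}, and it meets $S$. Hence $|\sigma y_m-y_m|\leq\e$. On the other hand, by \eqref{eq-zeta} and Lemma \ref{lemma-B}(2), the element $y_m+\rho\zeta_m\bt/p^m$ is bounded independently of $m$. So $|y_m|=|\rho|\,|\bt|\,p^m$ for large $m$. Lemma \ref{lemma-B}(3) now gives $|\rho|\,|\bt|\leq c_p\e$.
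\endproof

\emph{Proof of Proposition \ref{prop-lower}.} Let $Z$ be the set of paths with $\Pi=0$, and fix $\e$. By Lemma \ref{lemma-ld} there is $j$ such that, for every vertex $t$, a random path $(s_i)$ starting at $t$ satisfies
\begin{equation}\label{eq-tail}
|(f^i)'(s_i)|\leq\e/C_1\quad\textrm{for all }i\geq j
\end{equation}
with probability greater than $3/4$.

Suppose that the conditional probability of $Z$, given that $a_n=t$, exceeds $3/4$. Then more than half of the points $s\in f^{-j}(t)$ lie on a path from $t$ which satisfies \eqref{eq-tail} and continues a path in $Z$. Since $(f^n)'(t)\ne0$, such a path has $\lim_if^i(\tilde s_i)=t$. So $|f^j(\tilde s)-t|\leq\e$ by \eqref{eq-cauchy}. Thus $t\in E(j,\e)$.

Along almost every path in $Z$ this conditional probability tends to $1$, by the martingale convergence theorem. The law of $a_n$ tends to $\mu$, and closed Berkovich discs are closed sets. Hence Lemma \ref{lemma-E} gives
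$${\rm Prob}(Z)\leq\liminf_n{\rm Prob}\big(a_n\in E(j,\e)\big)\leq\mu\{r\leq c\e\}.$$
By Lemma \ref{lemma-lyap}, the right side tends to zero with $\e$.
\endproof

\section{The different and interpolation}\label{sec-interp}

In this section we prove Theorem \ref{thm-diff}, and we describe the asymptotic behavior of a Galois-equivariant map of trees.

\begin{defn}\label{defn-analytic}
Let $x_1,\ldots,x_q$ and $y_1,\ldots,y_q$ be two lists of distinct points of $\Omega\setminus\Cp$. The assignment $x_u\mapsto y_u$ is \emph{\bf analytic} if for every $u$ there is a polynomial $\Psi$ over $\Omega$ which maps $D_{x_u}$ into $D_{y_u}$, such that $\Psi(x_{u'})=y_{u'}$ whenever $x_{u'}\in D_{x_u}$.
\end{defn}

Dividing with remainder in normalized coordinates, one can always take $\Psi$ to be the Lagrange interpolation polynomial. So the notion depends only on the valued field generated by the points. A composition of analytic assignments is analytic.

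Let $(g,\beta)$ be a second pair over $k$ satisfying the assumptions of Section \ref{sec-discs}. Let $\phi:T(f,\alpha)\to T(g,\beta)$ be an isomorphism of rooted trees which commutes with $\Gal(\overline k/k)$. Then $k(a)=k(\phi(a))$ for every vertex $a$.

Fix $j\geq1$ and set $q=d^j$. Choose a random path $(a_n)$, a uniformly random index $0\leq n<N$, and a uniformly random ordering $x_1,\ldots,x_q$ of $f^{-j}(t)$, where $t=a_n$. Denote by $\nu_N$ the law of the point
\begin{equation}\label{eq-x}
\bx=(x_1,\ldots,x_q,y_1,\ldots,y_q),\qquad y_u=\phi(x_u).
\end{equation}
It is a measure on the Berkovich unit polydisc of dimension $2q$, which is compact and metrizable. We represent points of this polydisc by tuples in fields $\Omega$.

\begin{prop}\label{prop-interp}
Suppose $w(f)>0$, and let $\nu$ be a weak limit of a subsequence of the $\nu_N$. Then for $\nu$-almost every point both assignments $x_u\mapsto y_u$ and $y_u\mapsto x_u$ are analytic.
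\end{prop}

\subsection{An inequality for the different}
Let $k_1\subset k_2\subset\cdots$ be finite extensions of $k$ with union $\overline k$, and let $\pi_i$ be a uniformizer of $k_i$. Then $|\pi_i|\to1$. For a point \eqref{eq-x}, set
$$\Delta_i=\log|\fd_{k_i(x_1)/k_i(t)}|^{-1},\qquad J_i=\{u\mid x_u\textrm{ is conjugate to }x_1\textrm{ over }k_i(t)\}.$$
The standard bound for the different \cite[III, \S6]{Ser} gives $0\leq\Delta_i\leq\log(pq)$. For a set $J$ of indices, let $\Psi_J$ be the Lagrange polynomial with $\Psi_J(x_u)=y_u$ for $u\in J$.

\begin{lemma}\label{lemma-ineq}
Let $z,z',\rho,\rho'\in k_i$ satisfy $|x_1-z|<|\rho|$ and $|y_1-z'|<|\rho'|$. Put $J=J_i$ and $\Theta=\prod_{u\in J\setminus\{1\}}|x_u-x_1|/|\rho|$. Then
\begin{equation}\label{eq-ineq}
\max_{u\in J}|x_u-x_1|\leq|\rho|,\qquad\Theta\leq e^{-\Delta_i},\qquad\Theta\,\Big\|\frac{\Psi_J(z+\rho X)-z'}{\rho'}\Big\|\leq\frac{e^{-\Delta_i}}{|\pi_i|},
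\end{equation}
where $\|\cdot\|$ is the largest absolute value of a coefficient.
\end{lemma}

\proof Let $L=k_i(t)$ and $L'=k_i(x_1)$. The elements $x=(x_1-z)/\rho$ and $y=(y_1-z')/\rho'$ are integers of $L'$, and $x$ generates $L'$ over $L$. This gives the first inequality. If $P$ is the minimal polynomial of $x$, then $\Theta=|P'(x)|$, and $P'(x)\in\fd_{L'/L}$. This gives the second.

Since $\phi$ is equivariant, the polynomial in the third inequality is
$${\rm Tr}_{L'/L}\Big(\frac{y\,P(X)}{(X-x)P'(x)}\Big).$$
The trace maps $\fd_{L'/L}^{-1}$ into the integers of $L$, so $|{\rm Tr}_{L'/L}(b)|\leq|\fd_{L'/L}|\,|b|/|\pi_i|$ for all $b\in L'$. The third inequality follows.
\endproof

\subsection{Proofs of Theorem \ref{thm-diff} and Proposition \ref{prop-interp}}
Passing from $a_n$ to $a_{n+1}$ increases $\Delta$ by at most $\log(pd)$. A fixed finite extension of $k$ changes $\Delta$ by a bounded amount. Each level of the tree has at most one periodic vertex, so the subtrees at non-periodic vertices carry almost all paths. Therefore in Theorem \ref{thm-diff} we may assume that $\alpha$ is not periodic and that \eqref{eq-normal} holds. For that theorem we take $g=f$ and $\phi=id$ below.

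Take any sequence of integers $N\to\infty$, and denote expectations by $\mathbf E$. Passing to a subsequence, we assume that $\mathbf E\,\Delta(a_N)/N$ tends to a limit $\lambda$. We also assume that the joint law of $\bx$ and of all the $\Delta_i$ and $J_i$ tends to a measure $\hat\nu$, on the compact product space where they take values. By Proposition \ref{prop-lower} and Fatou's lemma, $\lambda\geq w$. The different is multiplicative in towers, so the average of $\Delta_i$ over $n$ telescopes, and
\begin{equation}\label{eq-mean}
\int\Delta_i\,d\hat\nu=j\lambda\qquad\textrm{for every }i .
\end{equation}

The law of $x_1$ under $\hat\nu$ is $\mu$. In particular, almost surely $f^j(x_1)$ is not a critical value of $f^j$, and the $x_u$ are the $q$ distinct points of its fibre. The hypotheses of Lemma \ref{lemma-ineq} are open conditions, and its conclusions are closed conditions on the open set where the $x_u$ are distinct. So the lemma holds $\hat\nu$-almost everywhere, simultaneously for all $i$ and all $z,z',\rho,\rho'$ in the countable dense subfield $k_i\cap\overline\mQ$.

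Fix a point where this is so. For large $i$ we can choose the parameters in $k_i$ in such a way that $|\rho|\to r(x_1)$ and $|\rho'|\to r(y_1)$ as $i\to\infty$. By \eqref{eq-ineq} and \eqref{eq-delta},
\begin{equation}\label{eq-squeeze}
e^{-\Delta_i}\ \geq\ \Theta\ \geq\ \prod_{u\ne1}\min\Big\{1,\frac{|x_u-x_1|}{|\rho|}\Big\}\ \longrightarrow\ \delta_j(x_1).
\end{equation}
The $\Delta_i$ are uniformly bounded. So \eqref{eq-mean}, Fatou's lemma and Lemma \ref{lemma-lyap} give
$$jw\leq j\lambda\leq\int\limsup_i\Delta_i\,d\hat\nu\leq-\int\log\delta_j\,d\mu=jw .$$
Thus $\lambda=w$, which proves Theorem \ref{thm-diff}.

For Proposition \ref{prop-interp}, we start with a sequence along which $\nu_N\to\nu$. By Theorem \ref{thm-diff} we have $w(g)=w(f)>0$, so $r(x_1)$ and $r(y_1)$ are almost surely positive. The equality just obtained shows that $\limsup_i\Delta_i=-\log\delta_j(x_1)$ almost everywhere.

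At such a point, choose a sequence of indices $i$ along which $e^{-\Delta_i}\to\delta_j(x_1)$ and $J_i=J$ is constant. Then $\Theta\to\delta_j(x_1)$ by \eqref{eq-squeeze}. Comparing with \eqref{eq-delta}, we see that $J$ contains every $u$ with $x_u\in D_{x_1}$. In the limit, the third inequality in \eqref{eq-ineq} says that $|\Psi_J(x)-y_1|\leq r(y_1)$ for $|x-x_1|\leq r(x_1)$. Since $\Psi_J(x_1)=y_1$, the polynomial $\Psi_J$ maps $D_{x_1}$ into $D_{y_1}$.

The same argument applies to every index in place of $1$, and with $f$ and $g$ interchanged. This proves Proposition \ref{prop-interp}.
\endproof

\section{Analytic monodromy and special maps}\label{sec-monodromy}

Let $t\in\Omega\setminus\Cp$. We say that \emph{the monodromy of $f^j$ is analytic at $t$} if, for every $\gamma$ in the Galois group of $f^j(X)=t$ over $\Cp(t)$, the assignment $x\mapsto\gamma(x)$ on $f^{-j}(t)$ is analytic. Note that $\gamma$ need not preserve the absolute value. The extensions of an absolute value to a Galois extension are all conjugate, so the property depends only on the Berkovich point defined by $t$.

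This is a strong form of the quasi-analyticity studied in \cite{Luk}, and it forces the map to be special.

\begin{prop}\label{prop-special}
Suppose that $w(f)>0$, and that for every $j$ the monodromy of $f^j$ is analytic at $\mu$-almost every point. Then $f$ is special.
\end{prop}

We use the following case of a theorem of Levin \cite{Lev}, see also \cite{GNY}.

\begin{thm}\cite{Lev}\label{thm-levin}
Let $f$ be a complex rational map of degree at least $2$, and let $U$ be a disc centered at a point of its Julia set. Suppose there is a sequence of distinct injective holomorphic maps $U\to\mP^1(\mC)$ which converges uniformly to the identity, and which preserve the Julia set and the measure of maximal entropy. Then $f$ is special.
\end{thm}

\emph{Proof of Proposition \ref{prop-special}.} By Lemma \ref{lemma-lyap}, the ergodic theorem and the invariance of $\mu$, there is $a\in\Omega\setminus\Cp$ such that $\delta_j(a)\to0$, and the monodromy of $f^j$ is analytic at $f^i(a)$ for all $i$ and $j$. Every $f^i(a)$ has the same two properties. Write $\delta_j=\delta_j(a)$, and set
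$$\Gamma_j=\Gal\big(\overline{\Cp(a)}/\Cp(f^j(a))\big),\qquad O_j=\{x\in D_a\mid f^j(x)=f^j(a)\},\qquad O=\bigcup_jO_j ,$$
where the algebraic closure is taken in $\Omega$. The groups $\Gamma_j$ increase with $j$. The set $O$ is infinite, by \eqref{eq-delta}.

\medskip
\emph{Step 1. Interpolation on $O$.} Let $F_j$ be the map $f^j:D_a\to D_{f^j(a)}$ in normalized coordinates. By Lemma \ref{lemma-disc}, a series in $\cO_\Omega[[z]]$ which vanishes on $O_j$ is divisible by $F_j$ in that ring, and $F_j\to0$ uniformly on smaller discs. In particular, a bounded analytic function on $D_a$ is determined by its values on $O$.

Let $\gamma\in\bigcup_j\Gamma_j$. For all large $j$ there is a polynomial $\Psi_j:D_a\to D_{\gamma(a)}$ which agrees with $\gamma$ on $O_j$. The difference $\Psi_{j+1}-\Psi_j$ is divisible by $F_j$. So the $\Psi_j$ converge to an analytic map
$$\Phi_\gamma:D_a\to D_{\gamma(a)},\qquad\Phi_\gamma|O=\gamma|O .$$
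If $\gamma(a)\in O$, then $D_{\gamma(a)}=D_a$, so $\gamma$ permutes $O_j$ for large $j$, and $\gamma(O)=O$. In particular, $\mathcal F=\Cp(O)$ is a Galois extension of $\Cp(a)$. Denote its Galois group by $H$.

\medskip
\emph{Step 2. The group $H$ is abelian.} For $\gamma\in\Gamma_0$, the map $\Phi_\gamma$ fixes $a$. By uniqueness $\Phi_{\gamma\gamma'}=\Phi_\gamma\circ\Phi_{\gamma'}$, so $\chi(\gamma)=\Phi_\gamma'(a)$ defines a homomorphism $\chi:H\to\Omega^\times$. We claim that it is injective.

Step 1, applied to $f^i(a)$, gives a self-map $\Phi_\gamma^{(i)}$ of $D_{f^i(a)}$. We have $F_i\circ\Phi_\gamma=\Phi_\gamma^{(i)}\circ F_i$, since the two sides agree on $O$. Suppose $\chi(\gamma)=1$. Then $\Phi_\gamma^{(i)}$ also has derivative $1$ at the origin, so $|\Phi^{(i)}_\gamma(z)-z|\leq|z|^2$. For $|z|\leq|p|^2$, formula \eqref{eq-H} gives
$$\delta_i\,|\Phi_\gamma(z)-z|=|\Phi_\gamma^{(i)}(F_i(z))-F_i(z)|\leq|F_i(z)|^2\leq\delta_i^2 .$$
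Letting $i\to\infty$ we get $\Phi_\gamma=id$, which proves the claim.

\medskip
\emph{Step 3. The group $H$ is finite.} Let $H_j$ be the open subgroup of $H$ which fixes $O_j$ pointwise. For $\gamma\in H_j$, the series $\Phi_\gamma(z)-z$ is divisible by $F_j$, so $|\chi(\gamma)-1|\leq\delta_j$. Thus $H_j$ is torsion free for some $j$. Let $m$ be its index.

We show that the inertia group of $H$ at each $x\in\mP^1(\Cp)$ is finite. By Abhyankar's lemma, it suffices to find an integer $N_x$ such that $\deg_yf^l$ divides $N_x\deg_xf^l$ whenever $f^l(y)=f^l(x)$. Here $\deg_y$ is the local degree at $y$, and $\deg_yf^l=\prod_{i<l}\deg_{f^i(y)}f$. A non-periodic critical point occurs at most once in the orbit of $y$. If $f^i(y)$ is periodic for some $i<l$, then $x$ is preperiodic, and we let $i_0$ be minimal with $f^{i_0}(x)$ periodic. Since $f$ is injective on periodic points, we then have $f^i(y)=f^i(x)$ if $i\geq i_0$. So we can take $N_x=(d!)^{2d-2+i_0}$, with $i_0=0$ if $x$ is not preperiodic.

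A finite subgroup of $H$ embeds in $H/H_j$, so all inertia groups are killed by $m$. They generate $H$ topologically, because $\mP^1$ is simply connected. As $H$ is abelian, it is killed by $m$. So $\chi$ embeds $H$ in the group of $m$-th roots of unity.

\medskip
\emph{Step 4. Conclusion.} Now $\mathcal F$ is the function field of a smooth projective curve $X$, and $a$ defines a map $\pi:X\to\mP^1$. Let $\Lambda_j$ be the finite group of automorphisms $\lambda$ of $X$ with $f^j\circ\pi\circ\lambda=f^j\circ\pi$, and let $\Lambda=\bigcup_j\Lambda_j$. Every point of $O_j$ equals $\gamma(a)$ for some $\gamma\in\Gamma_j$, and such a $\gamma$ preserves $\mathcal F$ by Step 1. Hence $\Lambda$ is infinite, and $X$ has genus at most $1$.

Identify $\Cp$ with $\mC$ as an abstract field. Then $\Lambda$ contains distinct elements $\lambda_n\to id$. Indeed, in genus $1$ the automorphism group is compact. In genus $0$ the groups $\Lambda_j$ are eventually cyclic or dihedral, so $\Lambda$ contains infinitely many rotations about one axis.

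Let $\pi^{-1}$ be a local inverse of $\pi$ on a small disc centered at a point of the Julia set. The maps $\sigma_n=\pi\circ\lambda_n\circ\pi^{-1}$ tend to the identity, and infinitely many of them are distinct. Each satisfies $f^j\circ\sigma_n=f^j$ for some $j$, so it preserves the Julia set and the measure of maximal entropy. By Theorem \ref{thm-levin}, $f$ is special.
\endproof

\section{The isogeny theorem}\label{sec-proof}

We use the equidistribution theorem of Yuan in the following form. A sequence of points is \emph{generic} if no infinite subsequence lies in a proper closed subset.

\begin{thm}\cite[Theorem 3.1]{Yuan}\label{thm-yuan}
Let $X$ be a geometrically irreducible projective variety over a number field $K'\subset\Cp$. Let $h$ be the height given by an ample line bundle with a semipositive adelic metric, and suppose $h(X)=0$. Then there is a probability measure $m_X$ on the Berkovich space of $X$ over $\Cp$, to which the $G_{K'}$-orbits of every generic sequence of points with heights tending to zero equidistribute.
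\end{thm}

There are countably many closed subsets of $X$ over $\overline{K'}$, so this has the following reformulation. For each continuous function $\varphi$ and each $\eta>0$, there is a proper closed subset outside of which every point of small enough height has orbit average of $\varphi$ within $\eta$ of $\int\varphi\,dm_X$.

\subsection{Proof of Theorem \ref{thm-main}}
Almost every path passes through a vertex $a$ such that neither $a$ nor $\phi(a)$ is periodic. Passing to the subtrees at $a$ and $\phi(a)$ over $K(a)$, we may assume that $\alpha$ and $\beta$ are not periodic. Fix an embedding $\overline K\subset\Cp$ which induces $v$. After a further finite extension and conjugation, both pairs satisfy \eqref{eq-normal} over $k=K_v$. By Theorem \ref{thm-diff} we have $w(g)=w(f)>0$. The hypotheses are now symmetric, so we may assume that $f$ is not special.

Let $\cE$ be the set of paths which are not algebraic. It is a $G_K$-invariant Borel set. Suppose that it has positive measure.

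\begin{lemma}\label{lemma-generic}
For every path in $\cE$ and every irreducible curve $\cC\subset\mP^1\times\mP^1$, the set of $n$ with $(a_n,\phi(a_n))\in\cC$ has density zero.
\end{lemma}

\proof Otherwise there is $l\geq1$ such that both $n$ and $n+l$ are in this set for infinitely many $n$. The points $a_n$ are distinct, and so are the points $\phi(a_n)$. So $\cC$ projects onto both factors, and $(f\times g)^l$ maps infinitely many of its points back into it. Thus $\cC$ is a periodic correspondence, and the path is algebraic.
\endproof

Fix $j\geq1$ and set $q=d^j$. Let $Y$ be the curve of tuples $(x_1,\ldots,x_q)$ of distinct points with a common image $t$ under $f^j$. Each component of $Y$ is a Galois cover of an open subset of the $t$-line. Its function field is the splitting field of $f^j(X)=t$, and its Galois group consists of the permutations of coordinates which preserve the component. Define $Y'$ in the same way for $g$. Let $K'$ be a finite extension of $K$ over which all components are defined.

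Let $Z=Y_0\times Y_0'$ be a component of $Y\times Y'$. The product of the smooth completions of $Y_0$ and $Y_0'$ is finite over $\mP^1\times\mP^1$. Pull back to it the canonically metrized line bundle $\cO(1,1)$ of $f\times g$. The resulting height is the pullback of the sum $\hat h_f+\hat h_g$ of the canonical heights, and the surface has height zero.

So Theorem \ref{thm-yuan} gives a measure $m_Z$. Deck transformations preserve heights and generic sequences, so $m_Z$ is invariant under the Galois group of $Y_0$, acting on the first factor alone. The image of $m_Z$ on the $t$-line is $\mu$, by the equidistribution of points of small canonical height on $\mP^1$ \cite{BR}. The same holds for $g$, so $m_Z$ is carried by $Z$.

The random point \eqref{eq-x} lies in $Y\times Y'$. Let $\nu_N'\leq\nu_N$ be the part of its law coming from the paths in $\cE$. Since $\phi$ commutes with $G_K$, the measure $\nu_N'$ is a combination of uniform measures on $G_{K'}$-orbits. The point \eqref{eq-x} lies over $(a_n,\phi(a_n))$, so its height is $O(d^{-n})$. By Lemma \ref{lemma-generic} and dominated convergence, the $\nu_N'$-mass of any proper closed subset of a component tends to zero.

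Hence, along a subsequence, $\nu_N\to\nu$ and $\nu_N'\to\sum_Zc_Zm_Z\leq\nu$, where $c_Z\geq0$ and $\sum c_Z$ is the measure of $\cE$. Choose $Z=Y_0\times Y_0'$ with $c_Z>0$. Then the conclusion of Proposition \ref{prop-interp} holds $m_Z$-almost everywhere.

By the invariance of $m_Z$, for almost every point this conclusion holds both for the point and for all its translates $(x_{\gamma(1)},\ldots,x_{\gamma(q)},y_1,\ldots,y_q)$, where $\gamma$ is in the Galois group of $Y_0$. So the assignments
$$x_u\mapsto y_u\qquad\textrm{and}\qquad y_u\mapsto x_{\gamma(u)}$$
are analytic, and so is their composition $x_u\mapsto x_{\gamma(u)}$. Thus the monodromy of $f^j$ is analytic at $\mu$-almost every point. This is true for every $j$, so $f$ is special by Proposition \ref{prop-special}. This contradiction proves Theorem \ref{thm-main}.
\endproof

\subsection{Proofs of Corollaries \ref{cor-pcf} and \ref{cor-rd}}
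Let $|\cdot|_v$ extend a standard absolute value of $\mQ$, and put $n_v=[K_v:\mQ_v]/[K:\mQ]$. Only finitely many $L_v(f)$ are non-zero, and
$$\sum_vn_vL_v(f)=\sum_c\hat h_f(c),$$
where $c$ runs over the critical points with multiplicity, see \cite{GOV}. If $f$ is post-critically finite, the right side is zero. At archimedean places we have $L_v(f)\geq\frac12\log d$ \cite{BD}. Therefore
$$\sum_{v\nmid\infty}n_v\max\{0,-L_v(f)\}\geq\tfrac12\log d>0 ,$$
and Corollary \ref{cor-pcf} follows.

The local different of $K(f^{-n}(\alpha))/K$ at $v$ is divisible by $\fd_{K_v(a)/K_v}$ for every $a\in V_n$. So by Theorem \ref{thm-diff}, the logarithm of the root discriminant is at least $\frac n2\log d-o(n)$. At a place with $L_v(f)<0$ the local different is unbounded, and so the $p$-part of the ramification index is unbounded. This proves Corollary \ref{cor-rd}.
\endproof

\section{Quadratic polynomials}\label{sec-quad}

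In this section $f=x^2+c$ and $g=x^2+c'$, where $c,c'\notin\{0,-2\}$. The following lemma is known, compare \cite{MS,GNY}. We include a proof for completeness.

\begin{lemma}\label{lemma-curves}
If $\cC$ is a periodic correspondence between $f$ and $g$, then $c=c'$, and $\cC$ has equation $y=f^m(x)$ or $x=f^m(y)$ for some $m\geq0$.
\end{lemma}

\proof Let $n\geq2$ be a period of $\cC$, and let $\pi,\rho$ be the two projections of its normalization. There is a self-map $h$ of the normalization with $f^n\circ\pi=\pi\circ h$ and $g^n\circ\rho=\rho\circ h$. The set $\pi^{-1}(\infty)\cup\rho^{-1}(\infty)$ is totally invariant under $h$. So the curve is rational, and this set has at most two points. If it has two, then $h$ is a powering map, and the rotations give symmetries of $f$ which contradict Theorem \ref{thm-levin}. So we may assume that $h$, $\pi$ and $\rho$ are polynomials.

If $\deg\pi$ is even, then $\pi=f\circ\pi_1$. This follows from Engstrom's theorem \cite{Eng}: if $A\circ B=A'\circ B'$ are polynomials and $\deg A$ divides $\deg A'$, then $A'=A\circ R$ for a polynomial $R$. Changing the sign of $\pi_1$ if necessary, we have $f^n\circ\pi_1=\pi_1\circ h$. By induction $\pi=f^m\circ\ell$, where $f^n\circ\ell=\ell\circ h$ and $\ell$ has odd degree.

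We claim that $\ell$ is linear. Otherwise let $z$ be a finite critical point of $\ell$, of local degree $e$, and let $b=\ell(z)$. Let $N$ be a multiple of $n$. The curve $f^N(X)=\ell(X')$ is irreducible, since the degrees are coprime, and so it is parametrized by $(\ell,h^{N/n})$. Comparing local degrees, we see that every $u\in f^{-N}(b)$ is either a critical value of $\ell$, or has $\deg_uf^N$ divisible by $e$. The sets $f^{-N}(b)$ have unbounded size, so $e$ is a power of $2$.

Moreover, the sets $U_N=\{u\in f^{-N}(b)\mid\deg_uf^N=1\}$ have bounded size along the multiples of $n$. For all $N$ we have $|U_{N+1}|=2|U_N\setminus\{c\}|$. If $b\ne c$, this forces $U_N=\{c,-c\}$ for all $N\geq1$. Then $f(c)=-c$, which is excluded. So $c$ is the only finite critical value of $\ell$, and then $e=\deg\ell$ is odd. This contradiction proves the claim.

In the same way $\rho=g^{m'}\circ\ell'$, where $\ell'$ is linear and $g^n\circ\ell'=\ell'\circ h$. So $\ell'\circ\ell^{-1}$ conjugates $f^n$ to $g^n$. Both are monic and even, so this map is $x\mapsto\zeta x$ with $\zeta^{2^n-1}=1$. Comparing coefficients gives first $c'=\zeta^2c$ and then $c'=\zeta^4c$. Hence $\zeta=1$ and $c=c'$, and $\cC$ is parametrized by $(f^m,f^{m'})$.
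\endproof

\subsection{Proof of Theorem \ref{thm-quad}}
It suffices to prove that $c=c'$ and $\alpha=\beta$, since the same result over $K(a)$ then gives $\phi(a)=a$ for every vertex $a$. To prove this we may replace $(\alpha,\beta)$ by any pair $(a,\phi(a))$. So we assume that $\alpha$ and $\beta$ are not periodic. Fix a place $v$ above $2$.

\medskip
\emph{Case 1: $|c|_v\leq1$ or $|c'|_v\leq1$.} One of the maps has Lyapunov exponent $\log|2|_v<0$. By Theorem \ref{thm-main} and Lemma \ref{lemma-curves} we have $c=c'$, and almost every path lies on one of the invariant curves $y=f^m(x)$ or $x=f^m(y)$. Since $\alpha$ and $\beta$ are not periodic, only one of these curves passes through $(\alpha,\beta)$. So this curve contains $(a,\phi(a))$ for every vertex $a$. As $\phi$ is bijective on each level, $m=0$. Thus $\alpha=\beta$.

\medskip
\emph{Case 2: $|c|_v>1$ and $|c'|_v>1$.} Put $z_j=f^j(0)$ and $z_j'=g^j(0)$, and let $H_j$ be the product of their absolute multiplicative heights. Below we raise absolute values to the powers $n_v$, so that they compute these heights. We have $|z_j|_v=|c|_v^{2^{j-1}}$, and similarly for $z_j'$, while $\log H_j=O(2^j)$. So there is $\kappa>0$ with
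\begin{equation}\label{eq-kappa}
\min\{|z_j|_v,|z_j'|_v\}\geq H_j^{\kappa}\qquad\textrm{for all }j\geq1 .
\end{equation}

For a vertex $a$ and $j\geq1$, the discriminant of $f^{j+1}(x)-a$ equals $f(z_j)-a$ modulo squares in $K(a)$. The Galois group of $K(a)$ acts with the same sign on the roots of $f^{j+1}(x)-a$ and of $g^{j+1}(x)-\phi(a)$. Hence
\begin{equation}\label{eq-square}
(f(z_j)-a)\,(g(z_j')-\phi(a))\ \textrm{ is a square in }K(a).
\end{equation}

We claim that the points $(z_j,z_j')$ are not Zariski dense. Fix a large $l$, and let $n=2^l$ and $M=K(V_l)$. For $a\in V_l$, let $y_a$ be a square root of $(f(X)-a)(g(X')-\phi(a))$. These radicands are independent modulo squares, since the $f(X)-a$ are squarefree and pairwise coprime. So the $R=2^n(n+1)^2$ functions
$$X^iX'^{\,i'}\prod_{a\in J}y_a,\qquad0\leq i,i'\leq n,\quad J\subset V_l,$$
are linearly independent. By \eqref{eq-square}, their values at $(z_j,z_j')$, for any choice of the square roots, form a vector $\bx_j\in M^R$. Its entries are $S$-integers for a fixed finite set $S$ of places of $M$, which includes the archimedean places and the places above $v$. At each $u\in S$, the entries are bounded by a constant times $(\max\{1,|z_j|_u\}\max\{1,|z_j'|_u\})^{2n}$.

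Let $u$ lie above $v$. For large $j$, the value of $y_a$ is $\pm z_jz_j'$ times the value of a fixed $u$-adically convergent power series over $M$ in $1/z_j$ and $1/z_j'$. We split the indices $j$ into finitely many classes according to all these signs, and fix one class. Then each of our functions is expanded at $u$ as $(XX')^{2n}$ times a power series in $1/X$ and $1/X'$.

Let $s$ be the largest integer with $s(s+1)\leq R$. Vanishing to order $s$ imposes at most $R/2$ linear conditions on such a series. So there are $R$ independent linear forms $\Lambda_{u,1},\ldots,\Lambda_{u,R}$ over $M$, at least half of which give series vanishing to order $s$. At the other places of $S$ we take the coordinate forms. By \eqref{eq-kappa},
$$\prod_{u\in S}\prod_{i=1}^R|\Lambda_{u,i}(\bx_j)|_u\ \ll\ H_j^{\,2nR-\kappa sR/2},$$
with a constant independent of $j$. We have $s/n\to\infty$ as $l\to\infty$, so the exponent is negative for a suitable $l$. Also the height of $\bx_j$ is $\ll H_j^{2n}$.

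The Subspace Theorem \cite[Chapter 7]{BG} says that the $S$-integral vectors for which such a product is bounded by a fixed negative power of the height lie in finitely many hyperplanes. So this holds for the $\bx_j$. Each hyperplane gives a non-zero element of $M[X,X',y_a]$, whose norm is a non-zero polynomial in $X$ and $X'$ vanishing at the corresponding points $(z_j,z_j')$. This proves the claim.

The Zariski closure of the orbit $(z_j,z_j')$ is mapped into itself by $f\times g$. So it contains a periodic curve with infinitely many points of the orbit. This curve projects onto both factors, and Lemma \ref{lemma-curves} gives $c=c'$.

Finally, suppose $\alpha\ne\beta$. Since $\alpha$ and $\beta$ are not post-critical, the curve
$$y^2=(f^2(x)-\alpha)(f^2(x)-\beta)$$
has genus $3$. By \eqref{eq-square} with $a=\alpha$, it has a $K$-rational point with $x=z_j$ for every $j$. This contradicts the finiteness theorem of Faltings \cite{Fal}. Hence $\alpha=\beta$, and the proof of Theorem \ref{thm-quad} is complete.
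\endproof

\end{document}
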